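\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\tr{\operatorname{tr}}
\newcommand\rank{\operatorname{rank}}
\newcommand\hgt{\operatorname{ht}}
\newcommand\dist{\operatorname{dist}}
\newcommand\Fit{\operatorname{Fit}}
\newcommand\U{\operatorname{U}}
\newcommand\op{\mathrm{op}}
\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\Q{\mathbf{Q}}
\def\F{\mathbf{F}}
\def\E{\mathbf{E}}
\def\P{\mathbf{P}}
\def\eps{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[Primitive groups, transitive sets]{Primitive linear groups and the width of transitive sets, without the classification}
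\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, without the classification of finite simple groups, that a non-alternating simple group with a nontrivial complex projective representation of degree $d$ has order at most $\exp(d^{20/21+o(1)})$. The same bound holds, modulo scalars, for every finite primitive linear group of degree $d$, unless it has a large alternating normal subgroup acting by copies of its natural module.

This gives a classification-free proof of Green's theorem on the width of transitive sets. We obtain that theorem in the stronger form conjectured by Sah, Sawhney and Zhao: for all $1\leq k\leq d$, every finite transitive set of unit vectors in dimension $d$ lies within distance $O(\log^{-1/2}(2d/k))$ of a subspace of codimension $k$.
\end{abstract}

\maketitle

\section{Introduction}

Write $\U_d$ for the unitary group of $\C^d$, and $Z_d$ for its subgroup of scalars. A finite group $G\leq \U_d$ is \emph{primitive} if $\C^d$ is not a direct sum of two or more nonzero subspaces permuted by $G$. The \emph{natural module} of $A_n$ or $S_n$ is the subspace $\mathbf 1^\perp$ of $\C^n$. We write $X\ll Y$ if $X\leq CY$, and $X\lessapprox Y$ if $X\leq CY\log^C(2d)$, for an absolute constant $C$.

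Our main results are the following two theorems. Their point is that the proofs make no use of the classification of finite simple groups (CFSG), or even of the odd order theorem.

\begin{theorem}\label{simple}
Let $\Gamma$ be a nonabelian finite simple group which is not alternating. If $\Gamma$ has a nontrivial complex projective representation of degree $d$, then $\log|\Gamma|\lessapprox d^{20/21}$.
\end{theorem}

\begin{theorem}\label{primitive}
Let $G\leq \U_d$ be finite and primitive. Then one of the following holds.
\begin{enumerate}
\item $\log[G:G\cap Z_d]\lessapprox d^{20/21}$.
\item $G$ has a normal subgroup isomorphic to $A_n$, with $n\geq d^{20/21}$, for which $\C^d$ is a direct sum of copies of the natural module.
\end{enumerate}
\end{theorem}

\emph{Earlier work.} Bounds of this kind go back to Jordan. The best published bound proved without CFSG is still Blichfeldt's, from the beginning of the last century, which has the shape $\exp(O(d^2/\log d))$; see \cite{blichfeldt} and the recent account of M\"uller \cite{muller}. With CFSG much more is known. The tables of Landazuri and Seitz \cite{ls} give $\log|\Gamma|\ll\log^2 d$ in Theorem \ref{simple}, and Collins \cite{collins} found the exact maximum of $[G:G\cap Z_d]$ for primitive $G$, which is $(d+1)!$ for large $d$.

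Theorem \ref{primitive} is a linear counterpart of Babai's theorem \cite{babai1,babai2} that a primitive permutation group of degree $n$, other than $A_n$ and $S_n$, has order at most $\exp(n^{1/2+o(1)})$. We do not reach the exponent $1/2$ here. For geometric purposes what matters is to pass below the exponent $1$: a set of $e^{o(d)}$ unit vectors is nearly orthogonal to a random direction, whereas a set of $e^{O(d)}$ unit vectors can be $\eps$-dense in the sphere.\vspace{8pt}

\emph{Transitive sets.} A finite set $X$ of unit vectors in $\R^d$ or $\C^d$ is \emph{transitive} if it is an orbit of a group of linear isometries. Answering a question of Zhao, Green \cite{green} proved that such a set lies within $O(1/\sqrt{\log d})$ of a hyperplane. His proof needs CFSG, precisely in order to know that non-alternating simple groups have no representations of very small degree. Theorem \ref{primitive} removes this dependence. Write $P_W$ for the orthogonal projection onto $W$.

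\begin{theorem}\label{width}
Let $1\leq k\leq d$, and let $X$ be a finite transitive set of unit vectors in $\R^d$ or $\C^d$. Then there is a $k$-dimensional subspace $W$ (real or complex, respectively) such that
\[ \sup_{x\in X}\Vert P_Wx\Vert\ll\frac1{\sqrt{\log(2d/k)}}.\]
\end{theorem}

\emph{Remarks.} The case $k=1$ is Green's theorem. Sah, Sawhney and Zhao \cite{ssz} proved the bound for $k\leq d/\log^C(3d)$, using CFSG. They also showed that it cannot be improved for any $k$, and conjectured that it holds for all $k$. Theorem \ref{width} proves this conjecture.

Gorodski, Lange, Lytchak and Mendes \cite{gllm} proved that all nontransitive isometric quotients of unit spheres of dimension at least two have diameter bounded below by an absolute constant. They observe that the case in which they use CFSG also follows from Green's theorem. That case is therefore now independent of CFSG as well.\vspace{8pt}

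\emph{Overview.} In Section \ref{sec-width} we deduce Theorem \ref{width} from Theorem \ref{primitive}, and in Section \ref{sec-prim} we deduce Theorem \ref{primitive} from Theorem \ref{simple}. The rest of the paper concerns a non-alternating simple group $\Gamma$. Sections \ref{sec-support} and \ref{sec-perm} show that if $\Gamma$ has a proper subgroup of index $n$, then $\log|\Gamma|\ll\log^5n$.

The difficulty is that a linear group, unlike a permutation group, does not come with subgroups of small index. In Section \ref{sec-subgroup} we give two ways of constructing them. First, if a spectral projection has denominators which are small compared with its rank, then the product formula forces it almost to commute with all its conjugates. In a representation of least degree this leads to a subgroup of index at most $2d$. Second, if a subspace is orthogonal to almost all of its translates, then a random contraction finds a subspace with a short orbit. In Section \ref{sec-sylow} we show that one of these constructions applies if $|\Gamma|$ has too many prime factors, or if some Sylow subgroup is too large.\vspace{8pt}

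\emph{Notation.} For a matrix $M$, $\Vert M\Vert$ is the Hilbert--Schmidt norm and $M^x=xMx^{-1}$. Expectations over finite sets are uniform. We often use Schur's lemma in the form
\begin{equation}\label{schur} \E_{x\in G}M^x=\frac{\tr M}{d}\,I \qquad (G\leq\U_d\text{ irreducible}).\end{equation}
The other standard results that we need are collected in the appendix.

\section{Transitive sets: reduction to the primitive case}\label{sec-width}

We follow the scheme of \cite{green,ssz}, in which $W$ is chosen at random from a distribution depending only on the group.

\begin{definition}
A group $G\leq\U_d$ is \emph{$(k,\eta)$-thin} if there is a random subspace $W$, always of dimension at least $k$, such that
$\E\sup_{g\in G}\Vert P_Wgv\Vert^2\leq\eta\Vert v\Vert^2$ for every $v\in\C^d$.
\end{definition}

\begin{proposition}\label{thin}
Every finite $G\leq\U_d$ is $(k,O(1/\log(2d/k)))$-thin, for $1\leq k\leq d$.
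\end{proposition}

\begin{proof}[Proof of Theorem \ref{width}, assuming Proposition \ref{thin}]
The group acts on the span of $X$ through a finite quotient, so we may take it to be finite. The complex case is now immediate. In the real case we may assume $2k\leq d$, and take a complex subspace $W'$ of dimension $2k$ satisfying the bound. The real symmetric matrix $Q=\operatorname{Re}P_{W'}$ has $0\leq Q\leq1$, trace $2k$ and rank at most $4k$. So it has at least $k$ eigenvalues which are at least $1/4$. Let $W$ be spanned by $k$ corresponding orthonormal eigenvectors. For real $x$ we have $\Vert P_Wx\Vert^2\leq4\langle Qx,x\rangle=4\Vert P_{W'}x\Vert^2$.
\end{proof}

The next lemma uses dyadic scales as in \cite{green} and random subspaces as in \cite{ssz}. The full range of $k$ is obtained by asking for delocalisation only on sets of dimension at least $k$.

\begin{lemma}\label{blocks}
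For $1\leq k\leq nm$, the group $\U_m\wr S_n$, acting on $n$ orthogonal blocks of dimension $m$, is $(k,\eta)$-thin with $\eta\ll1/\log(2\min(n,nm/k))$.
\end{lemma}
\begin{proof}
Put $\ell=\lceil k/m\rceil$, and $n_j=2^j\ell$ for $0\leq j\leq J:=\lfloor\log_2(n/\ell)\rfloor$. For each $j$ there is a subspace $W_j$ of the first $n_j$ blocks, of dimension $\ell m$, such that
\[ \Vert P_{W_j}P_E\Vert_{\op}^2\ll(j-i+1)2^{-(j-i)}\]
whenever $i\leq j$ and $E$ is a sum of $n_i$ of these blocks. Indeed a random subspace has this property with positive probability, by Lemma \ref{random} with $t=n_i\log(en_j/n_i)+2(j-i+1)$ and a union bound.

For a vector $v$, let $v^*\in\R^n$ list the norms of its blocks in decreasing order. Given $v$, there are unit vectors $w_j\in W_j$ with $\sup_g\Vert P_{W_j}gv\Vert\leq\langle v^*,w_j^*\rangle$. If $i\leq j$ then $w_i^*$ is supported on the first $n_i$ coordinates, so $\langle w_i^*,w_j^*\rangle\ll2^{-(j-i)/4}$. The Gram matrix of the $w_j^*$ thus has bounded row sums, and hence $\sum_j\langle v^*,w_j^*\rangle^2\ll\Vert v\Vert^2$. Taking $W=W_j$ with $j$ uniform gives $\eta\ll1/(J+1)$. Finally, $n/\ell\geq\max(1,\frac12\min(n,nm/k))$.
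\end{proof}

\begin{proof}[Proof of Proposition \ref{thin}, assuming Theorem \ref{primitive}]
Put $D=d/k$. We may assume that $D$ is large.

\emph{Primitive groups.} In case (1) of Theorem \ref{primitive}, take $W$ uniformly random of dimension $k$. Lemma \ref{random} and a union bound give
$\eta\ll(k+\log[G:G\cap Z_d])/d\ll D^{-1/100}$.

In case (2), identify $\C^d$ unitarily with $\mathbf 1^\perp\otimes\C^m\subset\C^n\otimes\C^m$. Every automorphism of $A_n$ comes from $S_n$, so by Schur's lemma every element of $G$ has the form $\pi\otimes u$ with $\pi\in S_n$ and $u\in\U_m$. Apply Lemma \ref{blocks} with $k+m$ in place of $k$, and intersect the resulting subspace with $\mathbf 1^\perp\otimes\C^m$, which has codimension $m$. This suffices, since $nm/(k+m)\geq\frac12\min(n,D)$ and $n\geq D^{20/21}$.

\emph{Irreducible groups.} Take the decomposition $\C^d=V_1\oplus\dots\oplus V_n$ of Lemma \ref{clifford}(2). If $n\geq\sqrt D$, use Lemma \ref{blocks}. Otherwise $\dim V_1\geq k\sqrt D$, and we take $W\subset V_1$ from the primitive case, applied to the stabiliser $H$ of $V_1$. Write $v=\sum_i\gamma_iv_i$, where $v_i\in V_1$ and $\gamma_i\in G$ maps $V_1$ to $V_i$. The component of $gv$ in $V_1$ is $hv_i$ for some $i$ and some $h\in H$. Therefore
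\[ \sup_{g\in G}\Vert P_Wgv\Vert^2\leq\sum_i\sup_{h\in H}\Vert P_Whv_i\Vert^2,\]
and we take expectations.

\emph{General groups.} Split $\C^d$ orthogonally into irreducible summands, of dimensions $d_i$. Suppose that those with $d_i\geq\sqrt D$ have total dimension at least $d/2$. In each of them apply the irreducible case with $k_i=\lceil2d_i/D\rceil$, noting that $d_i/k_i\gg\sqrt D$, and let $W$ be the direct sum of the subspaces obtained.

Otherwise, the summands with $d_i<\sqrt D$ can be grouped into $\gg\sqrt D$ mutually orthogonal invariant subspaces, each of dimension between $k$ and $k+\sqrt D$. Choosing one of these uniformly gives $\eta\ll D^{-1/2}$.
\end{proof}

\section{The primitive case: reduction to simple groups}\label{sec-prim}

Like Collins \cite{collins} and Green, we use the generalised Fitting subgroup. Green's argument needs an exponent $1/3$ in Theorem \ref{simple}, which we do not have. We replace his estimates for automorphism groups by the following lemma, a relative of the Alon--Roichman theorem \cite{ar}.

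\begin{lemma}\label{few}
Every finite $N\leq\U_d$ contains $O(\log(2d))$ elements such that any matrix commuting with them commutes with $N$.
\end{lemma}
\begin{proof}
Let $\mathcal M$ be the orthogonal complement of the commutant of $N$ in the space of matrices. Conjugation gives a unitary representation $\pi$ of $N$ on $\mathcal M$, with $\E_x\pi(x)=0$. The projection onto the fixed space of $\pi(x)$ is at most $\frac14(2+\pi(x)+\pi(x)^*)$. Hence, for any subspace $\mathcal C\subset\mathcal M$, the subspace of $\mathcal C$ fixed by $x$ has average dimension at most $\frac12\dim\mathcal C$. Start with $\mathcal C=\mathcal M$ and halve repeatedly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{primitive}, assuming Theorem \ref{simple}]
By Jordan's theorem we may assume that $d$ is large. Put $Z=G\cap Z_d$, and let $N=\Fit(G)Q_1\cdots Q_k$ be as in Lemma \ref{fitting}. Abelian normal subgroups of $G$ are scalar, so $C_G(N)=Z$. Thus $gZ$ is determined by the action of $g$ on the elements of $N$ given by Lemma \ref{few}. Conjugate matrices have equal determinants, so each of these elements has at most $d[N:Z]$ conjugates. Hence
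\begin{equation}\label{GN} \log[G:Z]\ll\log d\,(\log d+\log[N:Z]).\end{equation}

If $\Fit(G)$ had nilpotency class $c\geq3$, the $(c-1)$st term of its lower central series would be abelian and normal in $G$, but not central. So the class is at most $2$, and both the commutator subgroup and the centre of $\Fit(G)$ are scalar. Each nonscalar $x\in\Fit(G)$ is therefore conjugate to $\zeta x$ for some scalar $\zeta\neq1$, and has trace zero. Representatives for $\Fit(G)/Z$ are thus pairwise orthogonal matrices, and $[\Fit(G):Z]\leq d^2$.

The normal subgroup $Q_1\cdots Q_k$ acts on $\C^d$ by copies of a single module $V_1\otimes\dots\otimes V_k$, with $V_i$ a faithful irreducible $Q_i$-module. In particular $k\leq\log_2d$, the centre of $Q_i$ is scalar, and $[N:Z]\leq d^2\prod_i|\Gamma_i|$, where $\Gamma_i=Q_i/Z(Q_i)$.

If no $\Gamma_i$ is an alternating group of degree at least $d^{20/21}$, then Theorem \ref{simple} and \eqref{GN} give (1). Otherwise, say $\Gamma_1\cong A_n$ with $n\geq d^{20/21}$. By Lemma \ref{alternating}, $Q_1\cong A_n$ and $V_1$ is the natural module. Since $(n-1)^2>d$, no other $Q_i$ is isomorphic to $Q_1$. So $Q_1$ is normal in $G$, and (2) holds.
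\end{proof}

\section{Elements of small support}\label{sec-support}

The two results of this section are known consequences of CFSG; see \cite{liebeck-saxl,gluck}. We need proofs which avoid it.

\begin{proposition}\label{support}
There is an absolute $\delta_0\in(0,1)$ with the following property. Suppose that a nonabelian finite simple group $\Gamma$ acts transitively on a set with more than one point, and that some $g\neq1$ moves at most a proportion $\delta_0$ of the points. Then $\Gamma$ is alternating.
\end{proposition}
\begin{proof}
Among all such actions $\Omega$ and all $g\neq1$, choose a pair for which the proportion $\delta$ of moved points is least. We may assume that $g$ has prime order $p$. Let $\mu$ be the uniform probability measure on $\Omega$, and $X_h$ the set of points moved by $h$.

Let $h$ be a random conjugate of $g$, let $Q_h=X_g\cap X_h$, and let $\mathcal N$ be the event that $gh\neq hg$. By transitivity $\E\mu(Q_h)=\delta^2$. Minimality of $\delta$, applied to the action on the conjugacy class of $g$, gives $\P(\mathcal N)\geq\delta$. As Bochert observed, $[g,h]$ moves at most $3|Q_h|$ points, so $\mu(Q_h)\geq\delta/3$ on $\mathcal N$. Therefore
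\[ \tau:=\delta^{-2}\,\E\,1_{\mathcal N}\,\mu(Q_h)\in[\tfrac13,1].\]

\emph{Step 1: a module on which $g$ is a plane rotation.} On the real space $L^2(\mu)$ define
\[ Tf=\delta^{-2}\,\E_h\langle f,1_{X_h}\rangle1_{X_h}.\]
This operator is positive semidefinite and commutes with $\Gamma$. Also
\[ T1=1,\qquad\tr T=\frac1\delta,\qquad\tr T^2=\delta^{-4}\,\E\mu(Q_h)^2\geq\frac{\tau}{3\delta}.\]
Split $1^\perp$ into real irreducible modules $W_1,W_2,\dots$ on which $T$ acts as scalars $\lambda_1\geq\lambda_2\geq\cdots$. Each $W_i$ is faithful, and $\Gamma$ acts on it with determinant $1$. Since $\tr T^2\leq1+\lambda_1/\delta$, we have $\lambda_1\geq\tau/3-\delta$.

If $h$ commutes with $g$ then $g$ preserves $X_h$. So for $0<j<p$,
\begin{equation}\label{trace}
\sum_i\lambda_i\tr_{W_i}(1-g^j)=\tr\big(T(1-g^j)\big)=\delta^{-2}\,\E\,1_{\mathcal N}\,\mu(Q_h\setminus g^jQ_h)\leq\tau.
\end{equation}
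All terms on the left are nonnegative. Writing $W=W_1$, we obtain $\tr_W(1-g^j)\leq3/(1-9\delta)<3.5$ when $\delta$ is small.

The rank $m$ of $1-g$ on $W$ is positive and even, and the average of $\tr_W(1-g^j)$ over $j$ is $mp/(p-1)$. Hence $m=2$ and $p$ is odd. Some power of $g$ now has $\tr_W(1-g^j)=2+2\cos(\pi/p)$, which forces $p=3$. Consequently $\tr_{W_i}(1-g)\geq3$ for all $i$.

\emph{Step 2: near equality.} By \eqref{trace}, $\lambda_1+\lambda_2\leq\tau/3$, so $\lambda_2\leq\delta$. Thus
\[ \lambda_1/\delta\leq\tr T^2\leq2+\lambda_1^2\dim W.\]
The trace of $T$ on $W^\perp$, which is $1/\delta-\lambda_1\dim W$, is therefore at most $2/\lambda_1=O(1)$. This trace equals $\delta^{-2}\E\dist(1_{X_h},W)^2$, and the distance does not depend on $h$. So
\begin{equation}\label{nearW} \dist(1_{X_h},W)=O(\delta)\quad\text{for every conjugate }h.\end{equation}

The left side of \eqref{trace} is at least $3\lambda_1\geq\tau-3\delta$, so $\E\,1_{\mathcal N}\,\mu(Q_h\cap gQ_h)\leq3\delta^3$. Fix $h$ in $\mathcal N$ with $\mu(Q_h\cap gQ_h)\leq3\delta^2$. Only $O(\delta^2|\Omega|)$ of the $3$-cycles of $g$ meet $Q_h$ in more than one point. Since $\mu(Q_h)\geq\delta/3$, only $O(\delta^2|\Omega|)$ of them miss it. So there is a set $Y_0\subset X_g$, containing exactly one point of each $3$-cycle, with $\mu(Y_0\triangle Q_h)=O(\delta^2)$. Put $Y_j=g^jY_0$.

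\emph{Step 3: an action in which $g$ is a $3$-cycle.} Let $\Pi=1-\frac13(1+g+g^2)$. This is an orthogonal projection preserving $W$, and $\dim\Pi W=2$. We have
\[ \Pi1_{X_h}=\Pi1_{Q_h},\qquad1_{Y_0}=\Pi1_{Y_0}+\tfrac131_{X_g}.\]
By \eqref{nearW}, $1_{Y_0}$ is within $O(\delta)$ of $W$. So is $1_Y$, for every translate $Y$ of $Y_0$.

The vectors $\Pi1_{Y_0}$ and $\Pi1_{Y_1}$ have norm comparable to $\sqrt\delta$, make an angle $2\pi/3$, and lie within $O(\delta)$ of the plane $\Pi W$. Hence the plane $U$ which they span is within angle $O(\sqrt\delta)$ of $\Pi W$. It follows that $\Pi1_Y$ is within $O(\delta)$ of $U$, for every translate $Y$.

A function in $U$ has the same restriction to every triple $(\omega,g\omega,g^2\omega)$ with $\omega\in Y_0$. The restriction of $\Pi1_Y$ to such a triple is one of seven fixed vectors. So this restriction is the same for all but $O(\delta^2|\Omega|)$ triples. The common value cannot come from $Y$ containing exactly two points of the triple, because $\mu(Y)=\delta/3$. This leaves two possibilities:
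\begin{enumerate}
\item[(a)] $\mu(Y\triangle Y_j)=O(\delta^2)$ for some $j$;
\item[(b)] $\mu(Y\triangle gY)=O(\delta^2)$, and hence $\mu(Y\cap Y_0)\leq\delta/9+O(\delta^2)$.
\end{enumerate}
In both cases $\mu(Y\triangle Y_0)$ is either $O(\delta^2)$ or at least $\delta/3$. For small $\delta$, the condition $\mu(Y\triangle Y')<\delta/3$ therefore defines a $\Gamma$-invariant equivalence relation on the translates. The element $g$ permutes the classes of $Y_0,Y_1,Y_2$ cyclically, and by (b) it fixes all other classes. So $\Gamma$ acts faithfully on the classes as a transitive group generated by $3$-cycles. Such a group is alternating.
\end{proof}

The following is an averaged form of the commutator argument of Bieberbach and Frobenius. Put $\gamma=\delta_0/8$.

\begin{corollary}\label{ratio}
Let $G\leq\U_d$ be finite and irreducible, with $G/(G\cap Z_d)$ nonabelian, simple and not alternating. Then $|\tr g|\leq(1-\gamma)d$ for all nonscalar $g\in G$.
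\end{corollary}
\begin{proof}
Let $\ell(g)=\min_{|z|=1}\Vert g-z\Vert^2/d=2(1-|\tr g|/d)$. Choose a nonscalar $g$ for which $\ell=\ell(g)$ is least, and put $u=g-z$ for the optimal $z$. By \eqref{schur}, $\E_x\Vert uu^x\Vert^2=\E_x\Vert u^xu\Vert^2=\ell^2d$. Since $gg^x-g^xg=uu^x-u^xu$, we get $\E_x\ell([g,g^x])\leq4\ell^2$. So $[g,g^x]$ is nonscalar with probability at most $4\ell$. Proposition \ref{support}, applied to the action of $G/(G\cap Z_d)$ on the conjugacy class of the image of $g$, gives $4\ell\geq\delta_0$.
\end{proof}

\section{Permutation groups}\label{sec-perm}

Write $\kappa(\Gamma)$ for the largest number of distinct primes dividing the order of an element of $\Gamma$. The next proof uses Babai's splitting argument \cite{babai2} and random translates, as in Pyber's treatment of doubly transitive groups \cite{pyber}. Corollary \ref{ratio} takes the place of double transitivity.

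\begin{proposition}\label{perm}
Let $\Gamma$ be a nonabelian, non-alternating finite simple group with a proper subgroup of index $n$. Then $\kappa(\Gamma)\ll\log n$, and
\[ \log|\Gamma|\ll\kappa(\Gamma)^3\log^2n.\]
\end{proposition}
\begin{proof}
Let $\Omega$ be the coset space, with uniform measure $\mu$. For $g\in\Gamma$, a point is moved by the $p$-part of $g$ only if $p$ divides the length of its cycle. This happens for at most $\log_2n$ primes. Proposition \ref{support} now gives $\delta_0\kappa(\Gamma)\leq\log_2n$.

Let $t\ll\kappa(\Gamma)^3$ be the sum of the first $\kappa(\Gamma)+1$ primes. No subgroup of $\Gamma$ maps onto $S_t$. We claim that there is a set of fewer than $t$ points whose pointwise stabiliser has no orbit longer than $3n/4$.

Suppose not. Call $(\omega_1,\dots,\omega_t)$ \emph{generic} if each $\omega_i$ lies in the long orbit of the stabiliser of $\omega_1,\dots,\omega_{i-1}$. Generic tuples have distinct entries and form a single $\Gamma$-orbit. Given $\omega_1,\dots,\omega_{i-1}$, the possible pairs $(\omega_i,\omega_{i+1})$ form one orbit of their stabiliser, of size more than $n^2/2$. This orbit meets its transpose, and so equals it. The conditions on later entries do not depend on the order of the earlier ones. So the set of generic tuples is closed under permuting coordinates, and the setwise stabiliser of $\{\omega_1,\dots,\omega_t\}$ induces $S_t$. This contradiction proves the claim.

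Taking a union of orbits, we find $Y\subset\Omega$ with $\frac14\leq\mu(Y)\leq\frac34$ whose stabiliser has index at most $n^t$. Let $\rho(\omega,\omega')$ be the probability that a random translate of $Y$ contains exactly one of $\omega,\omega'$. Put $f=1_Y-\mu(Y)$. If $g\neq1$, then \eqref{schur} and Corollary \ref{ratio}, applied to each irreducible constituent of $1^\perp$, give
\[ \E_\omega\,\rho(\omega,g\omega)=\E_x\Vert(g^x-1)f\Vert^2\geq2\gamma\Vert f\Vert^2\geq3\gamma/8.\]
By a union bound, there are $O(\log n)$ translates of $Y$ which between them separate every pair with $\rho\geq3\gamma/8$. No $g\neq1$ can stabilise all of these, so $|\Gamma|\leq n^{O(t\log n)}$.
\end{proof}

\section{Two ways of finding a large subgroup}\label{sec-subgroup}

From now on $\Gamma$ is a nonabelian finite simple group, and $d$ is the \emph{least} degree of a nontrivial projective representation of $\Gamma$. Take such a representation to be unitary, and let $G$ be the full preimage of $\Gamma$ in $\operatorname{SU}_d$. Then $G$ is finite and irreducible, $Z=G\cap Z_d$ has order $d$, and $G/Z\cong\Gamma$. Every nontrivial real or complex representation of $\Gamma$ has dimension at least $d$.

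\subsection{Heights}

Choose a number field $K$, containing the $|G|$th roots of unity, over which the representation can be written. Let $\Lambda\subset K^d$ be a $G$-invariant full lattice over the ring of integers of $K$. Each embedding $K\to\C$ gives an irreducible representation of $G$, which we equip with an invariant inner product. For a $d\times d$ matrix $M$ over $K$, define
\[ \hgt(M)=\frac{\log[\Lambda+M\Lambda:\Lambda]}{[K:\Q]}.\]
Clearly $\hgt(M^x)=\hgt(1-M)=\hgt(M)$ for $x\in G$.

\begin{lemma}\label{height}
Let $M,M'$ be matrices over $K$.
\begin{enumerate}
\item $\hgt(M\pm M')$ and $\hgt(MM')$ are at most $\hgt(M)+\hgt(M')$.
\item If $qM\Lambda\subset\Lambda$ for a positive integer $q$, then $\hgt(M)\leq\rank(M)\log q$.
\item If $M$ is normal and $\Vert M\Vert_{\op}\leq\frac12$ in every embedding, then $\rank M\leq\hgt(M)/\log2$.
\end{enumerate}
\end{lemma}
\begin{proof}
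For (1), use $\Lambda+M\Lambda+M'\Lambda$ for the sum, and $\Lambda+M(\Lambda+M'\Lambda)$ for the product. For (2), note that $(\Lambda+M\Lambda)/\Lambda$ is a quotient of $M\Lambda/qM\Lambda$.

For (3), let $k=\rank M$. The product $\xi\in K^\times$ of the nonzero eigenvalues of $M$ is the sum of its principal $k\times k$ minors. Write $M$ in a basis of the localisation of $\Lambda$ at a prime $\mathfrak p$. By the Smith normal form, the $\mathfrak p$-part of $[\Lambda+M\Lambda:\Lambda]$ is the largest normalised $\mathfrak p$-adic absolute value of a minor, the empty minor included. It is therefore at least $|\xi|_{\mathfrak p}$. In every complex embedding $|\xi|\leq2^{-k}$. The product formula gives $k\log2\leq\hgt(M)$.
\end{proof}

\subsection{Projections of small height}

A \emph{spectral projection} of $g\in G$ is the projection onto a sum of eigenspaces of $g$. It is defined over $K$, and is an orthogonal projection in every embedding.

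\begin{proposition}\label{first}
Let $d$ be sufficiently large. Suppose that some element of $G$ has a spectral projection $P$ of rank $r$, where $0<r<d$, with
\[ \hgt(P)\leq\frac{\min(r,d-r)}{\log^7d}.\]
Then $\Gamma$ has a proper subgroup of index at most $2d$.
\end{proposition}
\begin{proof}
Put $\eps=\log^{-7}d$. Replacing $P$ by $1-P$ if necessary, assume that $r\leq d/2$.

\emph{Step 1: a balanced projection which almost commutes with its conjugates.} Set $Y_0=1$ and $Y_{j+1}=(1-P^{x_j})Y_j(1-P^{x_j})$. By \eqref{schur} we may choose $x_j$ so that the drop in trace, $\tr(Y_jP^{x_j})$, lies between $\frac rd\tr Y_j$ and $r$. After at most $d/r$ steps we reach a matrix $Y$ with $d/4\leq\tr Y\leq3d/4$ and $\hgt(Y)\leq2\eps d$.

In every embedding $Y$ is hermitian and $0\leq Y\leq1$. So Lemma \ref{height}(3) applies to $Y-Y^2$, and also to
\[ YY^x-Y^xY=(Y-\tfrac12)(Y^x-\tfrac12)-(Y^x-\tfrac12)(Y-\tfrac12).\]
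Both matrices therefore have rank $O(\eps d)$. Let $R$ be the orthogonal projection onto $\ker(Y-1)$. Then $\rank(Y-R)\ll\eps d$. Hence $\rho:=\tr R/d$ lies in $[\frac15,\frac45]$, and
\begin{equation}\label{almost}
\Vert RR^x-R^xR\Vert^2\leq\rank(RR^x-R^xR)\ll\eps d\qquad(x\in G).
\end{equation}

Put $X=R-\rho$ and $v=\rho(1-\rho)$. On the real space of hermitian matrices define
\[ \Phi(B)=\E_x\tr(BX^x)X^x.\]
This operator is positive semidefinite, commutes with conjugation by $G$, and has trace $\Vert X\Vert^2=vd$. An eigenspace with nonzero eigenvalue consists of traceless matrices. It is thus a nontrivial representation of $\Gamma$, and has dimension at least $d$. Consequently
\begin{equation}\label{Phi} \Vert\Phi\Vert_{\op}\leq v,\qquad\tr\Phi^2\leq v^2d.\end{equation}
This is the only place where the minimality of $d$ is essential.

\emph{Step 2: an approximate common eigenvector.} Let $R_1,R_2,\dots$ be independent random conjugates of $R$. Put $J_i=2R_i-1$ and $R_i(\pm1)=\frac12(1\pm J_i)$. For $s\in\{\pm1\}^m$ define
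\[ M_s=R_m(s_m)\cdots R_1(s_1),\qquad B_s=M_sM_s^*,\qquad t_s=\tr B_s.\]
Then $0\leq B_s\leq1$ and $\sum_sB_s=1$. Let $\Sigma_m=\E\sum_st_s^2$.

The two extensions of $s$ have traces $\rho t_s+y$ and $(1-\rho)t_s-y$, where $y=\tr(B_s(R_{m+1}-\rho))$. Given $R_1,\dots,R_m$, the variable $y$ has mean zero and variance $\langle\Phi B_s,B_s\rangle$. Therefore
\begin{equation}\label{recursion}
\Sigma_{m+1}=(1-2v)\Sigma_m+2\,\E\sum_s\langle\Phi B_s,B_s\rangle.
\end{equation}
By \eqref{Phi} we have $\langle\Phi B_s,B_s\rangle\leq vt_s$, so $\Sigma_{m+1}-d\leq(1-2v)(\Sigma_m-d)$. As $\Sigma_0=d^2$, there is some $m_0\ll\log d$ with $\Sigma_{m_0}\leq d+1$.

We claim that $\Sigma_m\geq(1-o(1))d$ for $m\leq m_0+1$. The maps $\mathcal E_j(B)=\frac12(B+J_jBJ_j)$ are contractions in Hilbert--Schmidt norm, and \eqref{almost} gives $\Vert\mathcal E_jJ_i-J_i\Vert\ll\sqrt{\eps d}$. Also $\sum_ss_iB_s=\mathcal E_m\cdots\mathcal E_{i+1}J_i$. Hence
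\[ \sum_s\Vert(1-R_i(s_i))M_s\Vert^2=\tfrac12\tr\big(J_i(J_i-\mathcal E_m\cdots\mathcal E_{i+1}J_i)\big)\ll m\sqrt\eps\,d.\]
Since $M_s^*=R_1(s_1)\cdots R_m(s_m)$, telescoping gives
\[ \Vert M_s-M_s^*M_s\Vert\leq\sum_i\Vert(1-R_i(s_i))M_s\Vert.\]
Thus $\sum_s\Vert M_s-M_s^*M_s\Vert^2\ll m^3\sqrt\eps\,d=o(d)$. Now $\sum_s\Vert M_s\Vert^2=d$ and $\Vert M_s^*M_s\Vert\leq t_s$, so the claim follows from the triangle inequality.

Taking $m=m_0$ in \eqref{recursion}, we find that
\[ \E\sum_s\langle\Phi B_s,B_s\rangle\geq(1-o(1))\,v\,\E\sum_st_s^2.\]
So some matrix $B=B_s/t_s$, positive semidefinite and of trace $1$, satisfies $\langle\Phi B,B\rangle\geq(1-o(1))v$.

\emph{Step 3: the subgroup.} For $x\in\Gamma$ put $f(x)=\tr(BB^x)$. Then $0\leq f(x)\leq f(1)\leq1$, and $\E f=1/d$ by \eqref{schur}. Define $\Psi$ in the same way as $\Phi$, with $B$ in place of $X$. Then $\tr(\Phi\Psi)=\langle\Phi B,B\rangle$ and $\tr\Psi^2=\E f^2$. By Cauchy--Schwarz and \eqref{Phi}, $\E f^2\geq(1-o(1))/d$. Hence $\E f(1-f)=o(1/d)$, and the set
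\[ \mathcal T=\{x\in\Gamma:f(x)\geq0.99\}\]
has density at least $(1-o(1))/d$. It is symmetric and contains the identity.

We have $\Vert B-B^x\Vert^2=2f(1)-2f(x)$. This is at most $0.02$ on $\mathcal T$, and so at most $0.32$ on $\mathcal T^4$. Thus $f\geq0.83$ on $\mathcal T^4$, which therefore has density at most $1/(0.83d)$. In particular $|\mathcal T^4|<2|\mathcal T|$.

We finish with an argument of Freiman. If $x\in\mathcal T^3$, then the subsets $x\mathcal T$ and $\mathcal T$ of $\mathcal T^4$ must meet, so $x\in\mathcal T^2$. Hence $\mathcal T^2$ is a subgroup. Its index lies between $0.83d$ and $2d$.
\end{proof}

\subsection{Subspaces orthogonal to most of their translates}

The next proof adapts Karger's contraction argument for counting small cuts \cite{karger}. A version for linear codes appears in \cite{kps}.

\begin{proposition}\label{second}
Let $U\subset\C^d$ be a nonzero subspace such that $\P_{x\in G}(xU\not\perp U)\leq k/d$, where $k<d/2$. Then $\Gamma$ has a proper subgroup of index at most $(ed)^{4k}$.
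\end{proposition}
\begin{proof}
For a subspace $E$, let $s(E)=d\,\P_x(xU\not\perp E)$. If $u\in U$ is a unit vector then $\E_x\Vert P_Exu\Vert^2=\dim E/d$, so $s(E)\geq\dim E$. Choose $E\neq0$ minimising $s(E)-\frac12\dim E$. Comparison with $U$ gives $\dim E\leq s(E)\leq2k<d$.

Set $E_0=\C^d$ and $E_{i+1}=E_i\cap(x_iU)^\perp$, with the $x_i$ independent and uniform in $G$. Suppose that $E_i$ contains $E$ with codimension $j\geq1$. By the choice of $E$ we have $s(E_i)\geq s(E)+j/2$. So, when the subspace next changes, it still contains $E$ with probability
\[ 1-\frac{s(E)}{s(E_i)}\geq\frac j{j+4k}.\]
The codimension strictly decreases at each such change. Hence the process visits $E$ with probability at least $\prod_{j=1}^d(1+4k/j)^{-1}\geq(ed)^{-4k}$.

The same holds for each translate of $E$, and the process visits at most one subspace of any given dimension. So $E$ has at most $(ed)^{4k}$ translates. Its stabiliser contains $Z$, and is proper because $G$ is irreducible.
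\end{proof}

\section{Bounding the Sylow subgroups}\label{sec-sylow}

We now prove Theorem \ref{simple}. It is enough to treat the least degree $d$, so we keep the notation of Section \ref{sec-subgroup}, with $\Gamma$ not alternating. By Jordan's theorem we may assume that $d$ is large. We may also assume that
\begin{equation}\label{big} \log|\Gamma|\geq d^{20/21}.\end{equation}
By Proposition \ref{perm}, $\Gamma$ then has no proper subgroup of index at most $2d$. So Proposition \ref{first} shows that every spectral projection $P$ satisfies
\begin{equation}\label{lower} \min(\rank P,\,d-\rank P)\leq\hgt(P)\log^7d.\end{equation}
An eigenvalue of $g$ with multiplicity $m$ forces $|\tr g|\geq2m-d$. By Corollary \ref{ratio}, every eigenvalue of a nonscalar element therefore has multiplicity
\begin{equation}\label{mult} m\leq(1-\gamma/2)d.\end{equation}

\subsection{Orders of elements}

\begin{lemma}\label{prime-order}
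Every prime $p$ dividing $|G|$ satisfies $p\lessapprox d$. If $a\in G$ is nonscalar of order $p$, then each eigenvalue of $a$ has multiplicity $\lessapprox d/p$.
\end{lemma}
\begin{proof}
Let $\zeta$ be an eigenvalue of $a$ with multiplicity $m$, and let $P$ project onto the sum of the other eigenspaces. Then
\[ \Lambda\cap P\Lambda\supset(a-\zeta)\Lambda=(a-\zeta)P\Lambda.\]
So $[\Lambda+P\Lambda:\Lambda]\leq[P\Lambda:(a-\zeta)P\Lambda]$. The latter index is the absolute norm of the determinant of $a-\zeta$ on the image of $P$. A difference of distinct $p$th roots of unity has absolute norm $p^{[K:\Q]/(p-1)}$. Hence $\hgt(P)\leq d\log p/(p-1)$, and \eqref{lower} and \eqref{mult} give
\[ 1\leq m\ll\frac{d\log p\,\log^7d}{p}.\]
This proves both assertions for any $p$ such that a nonscalar element of order $p$ exists. Every other prime factor of $|G|$ divides $|Z|=d$.
\end{proof}

The next lemma is essentially due to Blichfeldt.

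\begin{lemma}\label{exponent}
Every $p$-element of $G$ has order at most $pd^2$.
\end{lemma}
\begin{proof}
Let $\mathfrak p$ be a prime of $K$ above $p$. The kernel of the action on $\Lambda/\mathfrak p\Lambda$ is a normal $p$-subgroup of $G$, so it lies in $Z$. A $p$-element $g$ acts unipotently on this $d$-dimensional space. Thus $g^q\in Z$, where $q<pd$ is the least power of $p$ with $q\geq d$.
\end{proof}

\begin{lemma}\label{kappa}
We have $\kappa(\Gamma)\lessapprox1$.
\end{lemma}
\begin{proof}
Suppose that the image of $g\in G$ in $\Gamma$ has order divisible by $k$ distinct primes. Let $\xi$ be a random eigenvalue of $g$, counted with multiplicity. For each prime $p$ write $g=g_pg_{p'}$ and $\xi=\xi_p\xi_{p'}$ for the decompositions into $p$-part and $p'$-part. The chain rule for Shannon entropy gives
\[ \sum_pH(\xi_p\mid\xi_{p'})\leq H(\xi)\leq\log d.\]
So for one of our $k$ primes, $H(\xi_p\mid\xi_{p'})\leq(\log d)/k$. On each eigenspace of $g_{p'}$, choose a most frequent eigenvalue of $g_p$. A distribution with largest atom $\theta$ has entropy at least $1-\theta$. Therefore $\xi_p$ differs from the chosen value with probability at most $(\log d)/k$.

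Since $g_p$ is nonscalar, \eqref{mult} provides a spectral projection $P$ of $g_p$ with rank between $\gamma d/2$ and $(1-\gamma/2)d$. Let $P_0$ project onto those eigenspaces of $g_{p'}$ whose chosen eigenvalue is one of those selected by $P$. Then $\rank(P-P_0)\leq(d\log d)/k$.

Let $q$ and $q'$ be the orders of $g_p$ and $g_{p'}$. They are coprime, and both $qP$ and $q'P_0$ map $\Lambda$ into itself. So Lemma \ref{height}(2) gives
\[ \hgt(P)=\hgt(q'P)=\hgt\big(q'(P-P_0)\big)\leq\frac{d\log d\,\log q}{k}.\]
By Lemmas \ref{prime-order} and \ref{exponent}, $\log q\ll\log d$. Comparing with \eqref{lower} yields $k\ll\log^9d$.
\end{proof}

\subsection{The number of primes}

Call a prime factor $p$ of $|G|$ \emph{tame} if $p\nmid d$ and every element of order $p$ in $G$ has rational trace.

\begin{lemma}\label{primes}
The number of prime factors of $|G|$ which are not tame is $\lessapprox1$. The total number of prime factors is $\lessapprox d^{1/2}$.
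\end{lemma}
\begin{proof}
The first part uses a classical argument of Blichfeldt and Burnside. At most $\log_2d$ primes divide $d$. Let $p_1,\dots,p_k$ be the other primes which are not tame, and let $\chi$ be the character of $G$ on $\C^d$. Choose $a_i$ of order $p_i$ with $\chi(a_i)\notin\Q$. Choose an automorphism $\sigma_i$ of the $|G|$th cyclotomic field which moves $\chi(a_i)$ and fixes the roots of unity of order prime to $p_i$.

Evaluating at the $a_i$ shows that no nonempty product of distinct $\sigma_i$ fixes $\chi$. Hence $\psi=\prod_i(1-\sigma_i)\chi$ has inner product $1$ with $\chi$, and $\psi(g)\neq0$ for some $g$. The $\sigma_i$ commute, and $\sigma_i$ fixes $\chi(g)$ unless $p_i$ divides the order of $g$. So every $p_i$ divides the order of $g$. No $p_i$ divides $|Z|$, and thus $k\leq\kappa(\Gamma)\lessapprox1$.

Now let $p>d^{1/2}$ be tame, and let $a$ have order $p$. All primitive $p$th roots of unity occur as eigenvalues of $a$ with the same multiplicity $m'\geq1$. If $1$ has multiplicity $m$, then $pm'=d-m+m'$. By Lemma \ref{prime-order}, $m,m'\lessapprox d^{1/2}$. So $p$ divides one of $\lessapprox d^{1/2}$ positive integers close to $d$. Each of these has at most two prime factors exceeding $d^{1/2}$.
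\end{proof}

\subsection{Abelian subgroups}

The \emph{weights} of an abelian subgroup of $G$ are its $d$ linear characters on $\C^d$, counted with multiplicity. They generate its dual group. Let $r_p$ be the largest rank of an elementary abelian $p$-subgroup of $G$.

\begin{lemma}\label{sylow}
A Sylow $p$-subgroup $H$ of $G$ satisfies $\log|H|\ll r_p\log d$.
\end{lemma}
\begin{proof}
Let $A$ be a maximal abelian normal subgroup of $H$, so that $C_H(A)=A$. Lemma \ref{exponent} gives $|A|\leq(pd^2)^{r_p}$, and $p\lessapprox d$. The dual of $A$ is a $p$-group of rank at most $r_p$, so it is generated by at most $r_p$ of the weights. The group $H/A$ acts faithfully on this dual and permutes the weights. Hence $[H:A]\leq d^{r_p}$.
\end{proof}

We give one bound on $r_p$ for large primes and another for small primes.

\begin{lemma}\label{large-p}
We have $r_p\lessapprox1+d/p$. If $p$ is tame, then $r_p\lessapprox1+d/p^2$.
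\end{lemma}
\begin{proof}
Let $A$ be elementary abelian of rank $r=r_p\geq2$, and take weights $\lambda_1,\dots,\lambda_r$ forming a basis of its dual. Some $a\neq1$ is killed by $\lambda_1,\dots,\lambda_{r-1}$. It is nonscalar, and has the eigenvalue $1$ with multiplicity at least $r-1$. If $p$ is tame then all the $\lambda_i^j$ with $0<j<p$ are weights, so the multiplicity is at least $(p-1)(r-1)$. Now apply Lemma \ref{prime-order}.
\end{proof}

For small primes we construct a nonzero element of the integral group ring with small trace. This was suggested by Sanyal's theorem \cite{sanyal} that a Boolean function with few nonzero Fourier coefficients has small Fourier dimension.

\begin{lemma}\label{small-p}
We have $r_p\lessapprox p^{1/2}d^{37/42}$.
\end{lemma}
\begin{proof}
Let $A$ be elementary abelian of rank $r=r_p$, and regard its dual as a vector space over $\F_p$. Fix a basis $\lambda_1,\dots,\lambda_r$ consisting of weights. The \emph{support} of a weight is the set of indices occurring in its expansion in this basis.

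For $I\subset\{1,\dots,r\}$, let $N(I)$ be the sum of the sizes of the supports of those weights which are supported in $I$. For uniformly random $I$, a weight with support of size $w$ contributes $w2^{-w}\leq\frac12$ on average. So we may fix $I$ with $|I|\geq r/2$ and $N(I)\leq2d$.

Let $j$ be least with $p^j\geq4d/r$. Let $B$ be generated by $j$ independent random elements of $\bigcap_{i\in I}\ker\lambda_i$, so that $|B|\leq4pd/r$. A weight not supported in $I$ is trivial on $B$ with probability $p^{-j}$. We may therefore fix $B$ so that at most $r/4$ such weights are trivial on $B$. Let $\mathcal R$ be their span.

At least $r/4$ indices $i\in I$ have $\lambda_i\notin\mathcal R$. Among them, choose one which lies in the support of at most $8d/r$ of the weights supported in $I$. Choose $a_1\in A$ killed by every basis element except $\lambda_i$, and $a_2\in A$ killed by $\mathcal R$ but not by $\lambda_i$. Put
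\[ u=(2-a_1-a_1^{-1})(2-a_2-a_2^{-1})\sum_{b\in B}b,\]
and let $U$ be the image of $u$.

The space $U$ is the sum of the weight spaces for the weights which are trivial on $B$ and nontrivial at $a_1$ and $a_2$. One of these weights is $\lambda_i$. None lies in $\mathcal R$, so all of them are supported in $I$, and all have $i$ in their support. Thus $1\leq\dim U\leq8d/r$. In every embedding $u$ is positive semidefinite, with
\[ \tr u\leq16|B|\dim U\leq2^9p(d/r)^2.\]

For $x\in G$, the number $\tr(uu^x)$ is an algebraic integer which is nonnegative in every embedding. It vanishes exactly when $xU\perp U$. When it does not vanish, the product of its images under the embeddings is at least $1$, and so is their arithmetic mean. By \eqref{schur}, in each embedding its average over $x$ is $(\tr u)^2/d$. Therefore
\[ \P_x(xU\not\perp U)\leq k/d,\qquad\text{where }k=2^{18}p^2(d/r)^4.\]

If $k<d/2$, then Propositions \ref{second} and \ref{perm}, with Lemma \ref{kappa}, give $\log|\Gamma|\lessapprox k^2$. By \eqref{big} it follows that $d^{10/21}\lessapprox k$. This last inequality also holds if $k\geq d/2$. Rearranging it proves the lemma.
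\end{proof}

\subsection{Proof of Theorem \ref{simple}}

By Lemma \ref{sylow}, $\log|\Gamma|\lessapprox\sum_pr_p$, the sum being over the prime factors of $|G|$. Put $y=d^{1/21}$. Lemma \ref{small-p} gives
\[ \sum_{p\leq y}r_p\lessapprox y^{3/2}d^{37/42}=d^{20/21}.\]
For the remaining primes, Lemmas \ref{large-p} and \ref{primes} give
\[ \sum_{p>y}r_p\lessapprox d^{1/2}+\sum_{p>y}\frac d{p^2}+\frac dy\ll d^{20/21},\]
where the term $d/y$ accounts for the primes which are not tame. This proves Theorem \ref{simple}, and with it Theorems \ref{primitive} and \ref{width}.\qed

\appendix

\section{Standard facts}

None of these results depends on CFSG. Jordan's theorem is used only in the form that a finite subgroup of $\U_d$ has an abelian normal subgroup of index bounded in terms of $d$; see \cite{muller} for a short proof.

\begin{lemma}\label{random}
Let $E\subset\C^N$ be a subspace of dimension $s$, and let $W$ be a uniformly random subspace of dimension $k$. For $t\geq0$, with probability at least $1-e^{-t}$ we have $\Vert P_WP_E\Vert_{\op}^2\ll(k+s+t)/N$.
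\end{lemma}
\begin{proof}
Assume $N\geq2$, and write $W=uW_0$ with $u$ Haar distributed in $\U_N$. The norm is at most $2\max|\langle ua,b\rangle|$, where $a$ and $b$ run over $\frac14$-nets in the unit spheres of $W_0$ and $E$. These nets may be chosen so that there are at most $9^{2(k+s)}$ pairs. For each pair, $\P(|\langle ua,b\rangle|^2>y)\leq e^{-y(N-1)}$.
\end{proof}

\begin{lemma}\label{clifford}
Let $G\leq\U_d$ be finite and irreducible.
\begin{enumerate}
\item If $G$ is primitive and $N\lhd G$, then $\C^d$ is a sum of isomorphic irreducible $N$-modules. In particular, abelian normal subgroups are scalar.
\item There is an orthogonal decomposition $\C^d=V_1\oplus\dots\oplus V_n$, with $n\geq1$, such that $G$ permutes the $V_i$ transitively and the stabiliser of $V_1$ acts primitively on $V_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
See \cite[Corollary 6.12]{isaacs} and \cite[Section 2]{green} respectively.
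\end{proof}

\begin{lemma}\label{fitting}
Let $G$ be a finite group, $\Fit(G)$ its largest nilpotent normal subgroup, and $Q_1,\dots,Q_k$ its subnormal quasisimple subgroups. These $k+1$ groups commute with one another, $G$ permutes the $Q_i$ by conjugation, and $N=\Fit(G)Q_1\cdots Q_k$ contains $C_G(N)$.
\end{lemma}
\begin{proof}
See \cite[Section 31]{aschbacher}.
\end{proof}

\begin{lemma}\label{alternating}
Let $n$ be sufficiently large.
\begin{enumerate}
\item $\operatorname{Aut}(A_n)=S_n$.
\item The only nontrivial irreducible $A_n$-module of dimension less than $n(n-3)/4$ is the natural module.
\item A quasisimple group with central quotient $A_n$ is either $A_n$ or its double cover. Faithful representations of the double cover have degree at least $2^{\lfloor(n-2)/2\rfloor}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is classical, (2) follows from \cite{rasala}, and (3) is due to Schur \cite{schur}.
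\end{proof}

\begin{thebibliography}{99}

\bibitem{ar} N. Alon and Y. Roichman, \emph{Random Cayley graphs and expanders}, Random Structures Algorithms \textbf{5} (1994), 271--284.

\bibitem{aschbacher} M. Aschbacher, \emph{Finite group theory}, 2nd ed., Cambridge University Press, 2000.

\bibitem{babai1} L. Babai, \emph{On the order of uniprimitive permutation groups}, Ann. of Math. \textbf{113} (1981), 553--568.

\bibitem{babai2} L. Babai, \emph{On the order of doubly transitive permutation groups}, Invent. Math. \textbf{65} (1982), 473--484.

\bibitem{blichfeldt} H. F. Blichfeldt, \emph{Finite collineation groups}, University of Chicago Press, 1917.

\bibitem{collins} M. J. Collins, \emph{Bounds for finite primitive complex linear groups}, J. Algebra \textbf{319} (2008), 759--776.

\bibitem{gluck} D. Gluck, \emph{Sharper character value estimates for groups of Lie type}, J. Algebra \textbf{174} (1995), 229--266.

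\bibitem{gllm} C. Gorodski, C. Lange, A. Lytchak and R. A. E. Mendes, \emph{A diameter gap for quotients of the unit sphere}, arXiv:1903.12619.

\bibitem{green} B. Green, \emph{On the width of transitive sets: bounds on matrix coefficients of finite groups}, Duke Math. J. \textbf{169} (2020), 551--578. We refer to the corrected arXiv version.

\bibitem{isaacs} I. M. Isaacs, \emph{Character theory of finite groups}, Academic Press, 1976.

\bibitem{karger} D. R. Karger and C. Stein, \emph{A new approach to the minimum cut problem}, J. ACM \textbf{43} (1996), 601--640.

\bibitem{kps} S. Khanna, A. Putterman and M. Sudan, \emph{Code sparsification and its applications}, Proc. SODA 2024.

\bibitem{ls} V. Landazuri and G. M. Seitz, \emph{On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra \textbf{32} (1974), 418--443.

\bibitem{liebeck-saxl} M. W. Liebeck and J. Saxl, \emph{Minimal degrees of primitive permutation groups, with an application to monodromy groups of covers of Riemann surfaces}, Proc. London Math. Soc. \textbf{63} (1991), 266--314.

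\bibitem{muller} P. M\"uller, \emph{A note about Jordan's bound on the size of finite linear groups}, arXiv:2603.15813.

\bibitem{pyber} L. Pyber, \emph{On the orders of doubly transitive permutation groups, elementary estimates}, J. Combin. Theory Ser. A \textbf{62} (1993), 361--366.

\bibitem{rasala} R. Rasala, \emph{On the minimal degrees of characters of $S_n$}, J. Algebra \textbf{45} (1977), 132--181.

\bibitem{ssz} A. Sah, M. Sawhney and Y. Zhao, \emph{The cylindrical width of transitive sets}, arXiv:2101.11207.

\bibitem{sanyal} S. Sanyal, \emph{Fourier sparsity and dimension}, Theory Comput. \textbf{15} (2019).

\bibitem{schur} I. Schur, \emph{\"Uber die Darstellung der symmetrischen und der alternierenden Gruppe durch gebrochene lineare Substitutionen}, J. Reine Angew. Math. \textbf{139} (1911), 155--250.

\end{thebibliography}

\end{document}
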